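\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
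\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\subset}{\subseteq}

\title{Stable degeneration of families of klt singularities with varying local volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Z.~Chen proved that the K-semistable degenerations of the fibers of a locally stable family of klt singularities form a family, when the local volume is constant and the base is semi-normal. We prove a stable degeneration theorem with neither hypothesis. Every locally stable family has a universal degeneration, in which the base degenerates together with the total space. It commutes with base change, and its fibers are the K-semistable cones of least local volume and singularities of strictly larger local volume. It follows that finitely many weighted blow-ups make the local volume constant. We also prove that a flat family of klt singularities with constant local volume over a reduced base is automatically locally stable.
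\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local volume of an $n$-dimensional klt singularity $x\in(X,\Delta)$, defined by C.~Li \cite{Li18}, is
\[
\hvol(x;X,\Delta)=\inf_v A_{X,\Delta}(v)^n\cdot\vol(v),
\]
where $v$ runs over the real valuations centered at $x$. By the stable degeneration theorem \cite{Blu18,LX18,Xu20,XZ21,XZ25}, exactly one valuation $v$ with $A_{X,\Delta}(v)=1$ attains the infimum, and $\Spec\gr_v\cO_{X,x}$ is a K-semistable log Fano cone. We call $v$ \emph{the minimizer} and this cone \emph{the K-semistable degeneration}.

Consider now a family $\pi\colon(X,\Delta)\to S$ of klt pairs with a section $x$. Throughout, schemes are separated and essentially of finite type over a field of characteristic zero. Write $v_s$ and $\hvol(s)$ for the minimizer and the local volume of $x_s\in(X_s,\Delta_s)$. Chen \cite[Thm.~1.1]{Che24} proved that the valuation ideals $\fa_\lambda(v_s)$ are the fibers of one ideal sequence on $X$, which degenerates $X$ to a locally stable family of K-semistable cones over $S$. His hypotheses are:
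\begin{enumerate}[label=(\roman*),nosep]
\item $\hvol(s)$ is locally constant;
\item $S$ is semi-normal;
\item the family is locally stable, that is, $K_{X/S}+\Delta$ is $\bQ$-Cartier.
\end{enumerate}
We remove (i) and (ii) together. We also show that, over a reduced base, (i) implies (iii) near the section.

When the local volume jumps, so do the Hilbert functions of the cones, and no flat graded family over $S$ can contain them all. We therefore degenerate the base as well. Suppose that $\hvol(s)\ge V$ for all $s$, and let
\[
Z=\{s\in S:\hvol(s)=V\}.
\]
This set is closed. Every level set of $\hvol$ has this form once the closed set of smaller volumes is removed. Let $I\subset\cO_X$ be the ideal of the section. A \emph{filtration} is a finitely generated ideal sequence with real indices (\S\ref{ss:filt}). To allow non-reduced bases, we record the boundary by the natural map
\[
\phi\colon(\Omega^n_{X/S})^{\otimes m}\to\cO_X(m(K_{X/S}+\Delta)),
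\]
for an $m$ such that the target is invertible (Definition~\ref{def:family}).

\begin{defn}\label{def:degen}
A \emph{degeneration along $Z$} is a pair $(J,\fa)$ of filtrations, on $S$ and on $X$, such that:
\begin{enumerate}[label=(\alph*),nosep]
\item $J$ has cosupport $Z$, $I\subset\fa_{>0}$, and $J_\lambda\cO_X\subset\fa_\lambda\subset J_\lambda\cO_X+I$ for all $\lambda$.
\item $\gr_\fa\cO_X$ is flat over $\gr_J\cO_S$. For $s\in Z$ we have $\fa_\lambda\cO_{X_s}=\fa_\lambda(v_s)$, and the induced map $\gr_\fa\cO_X\otimes_{\gr_J\cO_S}\kappa(s)\to\gr_{v_s}\cO_{X_s}$ is bijective.
\item $\phi$ has order $\ge-m$ for $\fa$, in the sense of \eqref{eq:order}.
\end{enumerate}
\end{defn}

Condition (a) says that $\pi$ and $x$ respect the filtrations. Condition (c) makes the boundary degenerate along with $X$.

\begin{thm}\label{thm:main}
Let $\pi\colon(X,\Delta)\to S$ be a locally stable family of klt singularities over an arbitrary, possibly non-reduced, base. Let $V$ and $Z$ be as above. There is a degeneration $(J,\fa)$ along $Z$ with the following properties.
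\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item It is universal, hence unique. Namely, a filtration $J'$ with cosupport $Z$ belongs to a degeneration $(J',\fa')$ if and only if $J\subset J'$. In that case $\fa'$ is generated by $J'$ and $\fa$, and $\gr_{\fa'}\cO_X$ is the base change of $\gr_\fa\cO_X$ along $\gr_J\cO_S\to\gr_{J'}\cO_S$.
\item Its formation commutes with every base change $T\to S$.
\item The morphism
\[
X_0=\Spec_S\gr_\fa\cO_X\longrightarrow S_0=\Spec_S\gr_J\cO_S,
\]
with the section and boundary induced by $x$ and $\phi$, is a locally stable family of klt singularities. It is equivariant for the torus given by the grading. Its fiber over a point $s$ of the zero section $Z\subset S_0$ is the K-semistable degeneration of $x_s\in(X_s,\Delta_s)$.
\item Its local volume at every point of $S_0\smallsetminus Z$ is strictly larger than $V$.
\end{enumerate}
\end{thm}

If $Z=S$ and $S$ is reduced, then $J_{>0}=0$ and $S_0=S$. For semi-normal $S$ this case is Chen's theorem, which is an input to our proof. In general, $J$ measures how fast the family moves away from $Z$, and $S_0$ is a weighted normal cone that parametrizes the singularities appearing in the normal directions.

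Our second result removes (iii) from Chen's theorem. It is a local analogue of Koll\'ar's criterion that constant volume of the log canonical class implies stability \cite[Ch.~5]{Kol23}.

\begin{thm}\label{thm:auto}
Let $S$ be reduced. Let $\pi\colon X\to S$ be flat and of finite type, with normal fibers of pure dimension $n$ and a section $x$. Let $\Delta$ be an effective relative Mumford $\bQ$-divisor such that every $(X_s,\Delta_s)$ is klt. If $\hvol(s)$ is locally constant, then:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $K_{X/S}+\Delta$ is $\bQ$-Cartier near $x(S)$.
\item There is a filtration $\fa$ on $X$ with $S$-flat quotients and fibers $\fa_\bullet(v_s)$. The morphism $\Spec_S\gr_\fa\cO_X\to S$ is a locally stable family whose fibers are the K-semistable degenerations.
\end{enumerate}
\end{thm}

Some hypothesis is needed for (1). A smoothing of the cone over the twisted cubic has klt fibers and is not $\bQ$-Gorenstein; its local volume jumps from $4/3$ to $4$.

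Since the inequality in Theorem~\ref{thm:main}(4) is strict, iteration reduces every locally stable family to one of constant local volume.

\begin{thm}\label{thm:tower}
Let $\pi\colon(X,\Delta)\to S$ be a locally stable family of klt singularities over an integral scheme. There are stack-theoretic weighted blow-ups
\[
S^{(r)}\to\cdots\to S^{(1)}\to S^{(0)}=S
\]
and locally stable families of klt singularities $X^{(i)}\to S^{(i)}$, with $X^{(0)}=X$, such that:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item The center of $S^{(i+1)}\to S^{(i)}$ is supported on the locus $Z^{(i)}\ne S^{(i)}$ of least local volume, and the least local volume strictly increases at each step.
\item There is an affine morphism $X^{(i+1)}\to X^{(i)}\times_{S^{(i)}}S^{(i+1)}$ which is an isomorphism of pointed pairs over the complement of $Z^{(i)}$.
\item $X^{(r)}\to S^{(r)}$ has constant local volume, so it degenerates to a family of K-semistable cones over $S^{(r)}$.
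\end{enumerate}
The number $r$ is bounded in terms of $n$, $m$ and $\min_s\hvol(s)$.
\end{thm}

Unlike the pair $(J,\fa)$, this tower involves a choice: at each step we approximate real weights by rational ones.

The closest earlier work on varying local volume is due to Odaka \cite{Oda24a}. For a Gorenstein family over a smooth curve, he constructs after a finite base change a modification that increases the local volume, and he deduces termination from \cite{XZ24}. We use the same termination argument. His construction follows the semistable reduction theory of \cite{AHH23,Oda24b}. It uses auxiliary embeddings and is shown to be canonical only conditionally. Theorem~\ref{thm:main} applies to pairs over bases of any dimension, and involves no choice and no base change.

\begin{exmp}\label{ex:cusp}
Over $S=\bA^4$ with coordinates $a,b,c,d$, consider the pairs $(\bA^2,\frac12(h=0))$ at the origin, where
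\[
h=y^2-x^3+2bxy+ax^2+cy+dx.
\]
The local volume is $2/3$, $1$ or $2$ according as the curve has a cusp, a node or a smooth point there. For $V=2/3$, the filtration $J$ is generated by $a-b^2$, $c$ and $d-bc$ in degrees $1$, $3/2$ and $2$. The filtration $\fa$ is generated by $J$ together with $x$ and $y+bx$ in degrees $1$ and $3/2$. See \S\ref{ss:example}.
\end{exmp}

\subsection*{Outline of the proof}
Lift generators of the filtrations $\fa_\bullet(v_s)$ from $Z$ to its formal neighborhood. The equations of the cones, and those expressing $\phi$, then acquire terms of lower degree. The coefficients of these terms generate a filtration on the base, which depends on the lifting. A K-semistable cone has no vector field of negative weight that fixes its vertex and boundary. We use this to find one lifting whose filtration is contained in all the others (Theorem~\ref{thm:normal}). This step is modeled on the Tschirnhaus transformation and the coefficient ideals of resolution of singularities; compare \cite{ATW24}.

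A point of $S_0\smallsetminus Z$ gives a deformation of negative weight of a cone, in the sense of Pinkham \cite{Pin74}, with non-zero normal form. If its local volume were $V$, Chen's theorem over $\bA^1$ would force the normal form to vanish.

The use of negative weight vector fields to pass from normal to reduced bases follows the theory of Harder--Narasimhan strata \cite{Nit11,HL14}. For Theorem~\ref{thm:auto}, we compare local volumes on a small modification of the kind used in \cite[Thm.~5.41]{Kol23}.

\section{Preliminaries}

\subsection{Locally stable families}
Fix positive integers $n$ and $m$. The following way of recording a boundary is due to Koll\'ar; see \cite{KP17}.

\begin{defn}\label{def:family}
A \emph{locally stable family of klt singularities} over $S$ consists of a flat affine morphism $\pi\colon X\to S$ of finite type with normal fibers of pure dimension $n$, a section $x$, a line bundle $L$ on $X$, and a homomorphism $\phi\colon(\Omega^n_{X/S})^{\otimes m}\to L$. We require that each $\phi_s$ be non-zero at the generic points of $X_s$ and that $(X_s,\Delta_s)$ be klt. Here $m\Delta_s$ is the closure of the zero divisor of $\phi_s$ on the smooth locus of $X_s$.
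\end{defn}

For reduced $S$ and sufficiently divisible $m$, this is the notion used in \cite{Kol23,Che24}. Indeed, let $\Delta$ be an effective relative Mumford $\bQ$-divisor. Then a multiple $m\Delta$ is a relative Cartier divisor on an $S$-smooth open set $j\colon X^\circ\hookrightarrow X$ whose complement has codimension $\ge2$ in every fiber. Local stability says that, for suitable $m$, the sheaf $\omega_{X^\circ/S}^{\otimes m}(m\Delta)$ extends to a line bundle $L$. The natural map from $(\Omega^n_{X^\circ/S})^{\otimes m}$ extends to $X$ because $L=j_*j^*L$. Conversely, $\phi$ cuts out $m\Delta$ on the smooth locus of $\pi$.

Our constructions are local on $S$ and depend only on a neighborhood of the section. So we may assume that $S=\Spec A$, $X=\Spec R$, and $L$ is trivial. We then view $\phi$ as the map $R^{mn}\to R$ given by
\[
\phi(g_1,\dots,g_{mn})=\phi\bigl((dg_1\wedge\dots\wedge dg_n)\otimes\dots\otimes(dg_{mn-n+1}\wedge\dots\wedge dg_{mn})\bigr).
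\]
It is an $A$-derivation in each variable and alternates in each block of $n$ variables. We call such a map a \emph{bracket}. Brackets extend to localizations, completions and base changes.

\subsection{Filtrations}\label{ss:filt}
An \emph{ideal sequence} on a Noetherian ring $A$ is a decreasing family of ideals $J_\lambda$, $\lambda\in\bR$, with $J_\lambda J_\mu\subset J_{\lambda+\mu}$ and $J_\lambda=A$ for $\lambda\le0$. Put
\[
J_{>\lambda}=\bigcup_{\mu>\lambda}J_\mu,\qquad \gr_JA=\bigoplus_\lambda J_\lambda/J_{>\lambda}.
\]
We call $J$ a \emph{filtration} if it is generated by finitely many elements $c_j$ in degrees $\lambda_j>0$. This means that $J_\lambda$ is generated by the monomials in the $c_j$ of degree $\ge\lambda$. On a scheme we require this locally.

For a filtration, the classes of the $c_j$ generate $\gr_JA$ over $A/J_{>0}$, the degrees of $\gr_JA$ form a discrete set, and the $J_\lambda$ are cofinal with the powers of $J_{>0}$. The \emph{cosupport} is the set $V(J_{>0})$.

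Let $\hat A$ be the completion of $A$ along an ideal $\fn$. Filtrations with cosupport $V(\fn)$ on $A$ and on $\hat A$ correspond to each other and have the same graded rings. To descend finite generation, choose $k$ with $\fn^k\hat A\subset J_{\max\lambda_j}$, approximate the $c_j$ modulo $\fn^k$, and add generators of $\fn^k$ in degree $\max\lambda_j$.

A bracket has \emph{order $\ge-a$} for an ideal sequence $\fa$ on $R$ if
\begin{equation}\label{eq:order}
\phi(\fa_{\lambda_1},\dots,\fa_{\lambda_{mn}})\subset\fa_{\lambda_1+\dots+\lambda_{mn}-a}\qquad\text{for all }\lambda_1,\dots,\lambda_{mn}.
\end{equation}
This condition is independent of the trivialization of $L$ and is preserved by base change. It gives a bracket $\gr\phi$ on $\gr_\fa R$, homogeneous of degree $-a$. If $J_\lambda R\subset\fa_\lambda$ for all $\lambda$, then $\gr\phi$ is multilinear over $\gr_JA$.

\subsection{Local volumes}
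We use the following known results.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item \cite{Blu18,LX18,Xu20,XZ21,XZ25} A klt singularity has a unique minimizer $v$ of log discrepancy $1$. It is quasi-monomial, $\gr_v\cO_{X,x}$ is finitely generated, and the induced degeneration $(C,\Delta_C)$ is klt. The valuation $\mathrm{wt}$ given by the grading has log discrepancy $1$ and is the minimizer at the vertex of $(C,\Delta_C)$. The local volume and the ideals $\fa_\lambda(v)$ commute with extension of the ground field; see \cite[\S5.2]{Che24}.
\item \cite{BL21} In a locally stable family, $\hvol(s)$ is lower semi-continuous.
\item \cite[Thm.~1.2]{XZ24}, \cite[Thm.~1.6]{LiuX19} The local volumes of $n$-dimensional klt singularities with coefficients in $\frac1m\bZ$ lie in $(0,n^n]$ and accumulate only at $0$.
\item \cite[Thm.~1.1]{Che24} Let $S$ be normal and $\hvol(s)$ constant in a locally stable family. Then there is an ideal sequence $\fa$ on $X$ such that each $\cO_X/\fa_\lambda$ is finite and flat over $S$, $\fa_\lambda\cO_{X_s}=\fa_\lambda(v_s)$ for all $s$, and $\gr_\fa\cO_X$ is of finite type over $S$.
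\end{enumerate}
\end{thm}

Statement (2) over an arbitrary base follows from the case of a normal base, by passing to the normalization of $S_{\mathrm{red}}$.

\begin{lem}\label{lem:order}
Let $x\in(X,\Delta)$ be a klt singularity over a field, given by a bracket $\phi$.
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item For the minimizer $v$, the bracket has order $\ge-m$ for $\fa_\bullet(v)$, and $\gr\phi$ defines $\Delta_C$.
\item Let $w$ be a valuation centered at $x$ whose graded ring is finitely generated of dimension $n$. If $\phi$ has order $\ge-m$ for $\fa_\bullet(w)$, then $A_{X,\Delta}(w)\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
On a smooth birational model with local coordinates $z_1,\dots,z_n$, the function $\phi((dz_1\wedge\dots\wedge dz_n)^{\otimes m})$ is a local equation of $m$ times the crepant pullback of $\Delta$. We use this in both parts.

(1). We recall the multiple degeneration of \cite[\S4]{XZ25}; see also \cite[\S4.2]{Che24}. The valuation $v$ is monomial, with weights $\alpha\in\bR_{>0}^r$, on a Koll\'ar model $(Y,E_1+\dots+E_r)$. For $\nu\in\bZ^r$ put $I_\nu=\{g:\mathrm{ord}_{E_i}g\ge\nu_i\text{ for all }i\}$. Then $\fa_\lambda(v)=\sum_{\langle\alpha,\nu\rangle\ge\lambda}I_\nu$. The algebra $\mathcal R=\bigoplus_\nu I_\nu t^{-\nu}$, with the closure of $\Delta\times\Gm^r$, defines a locally stable family of klt pairs over $\bA^r$ with central fiber $(C,\Delta_C)$.

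The divisor $t_i=0$ is prime. Take coordinates at the generic point of $E_i$ with $E_i=(z_1=0)$. Then $z_1/t_i,z_2,\dots,z_n$ are relative coordinates at the generic point of $t_i=0$. In these coordinates $\phi$ has order
\[
m(1-A_{X,\Delta}(E_i))-m=-mA_{X,\Delta}(E_i)
\]
along $t_i=0$. Put $b_i=mA_{X,\Delta}(E_i)$. By normality, $t^b\phi$ is a bracket on $\mathcal R$, and its zero divisor is the closure of $m\Delta\times\Gm^r$. Thus $\phi(I_{\nu^1},\dots,I_{\nu^{mn}})\subset I_{\sum\nu^k-b}$, and the restriction of $t^b\phi$ to $C$ defines $\Delta_C$. Since $\langle\alpha,b\rangle=mA_{X,\Delta}(v)=m$, this proves (1).

(2). The valuation $w$ is Abhyankar, hence quasi-monomial \cite[Prop.~3.7]{JM12}. Choose local coordinates on a smooth model such that $w$ is monomial in $z_1,\dots,z_r$ and the remaining $z_i$ are units. The first paragraph gives
\[
w\bigl(\phi((d\log z_1\wedge\dots\wedge d\log z_n)^{\otimes m})\bigr)=-mA_{X,\Delta}(w).
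\]
By the quotient rule, the inequality $w(\phi(g_1,\dots,g_{mn}))\ge\sum w(g_k)-m$ extends to rational functions. So the left side is at least $-m$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $C=\Spec B$, with bracket $\phi_B$, be the K-semistable degeneration of a klt singularity. Let $\partial$ be a homogeneous derivation of $B$ over the ground field, of negative degree. If $\partial B_+\subset B_+$ and the Lie derivative of $\phi_B$ along $\partial$ vanishes, then $\partial=0$.
\end{lem}

\begin{proof}
The derivation is locally nilpotent. Its exponential is an automorphism of $(C,\Delta_C)$ that fixes the vertex, so it preserves the unique minimizer $\mathrm{wt}$. If $b$ is homogeneous and $\partial b\ne0$, then $\mathrm{wt}(b+\partial b+\partial^2b/2+\cdots)<\mathrm{wt}(b)$. This is a contradiction.
\end{proof}

\section{Normal forms}\label{sec:normal}

\subsection{Admissible pairs}
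In this section $A$ is a Noetherian $\bQ$-algebra, complete along an ideal $\fn$. Let $R=A\oplus I$ be a Noetherian flat $A$-algebra, where $I$ is an ideal. Assume that $R$ is complete along $\fn R+I$ and carries a bracket $\phi$. All ideals of $A$ and $R$ are closed. A bar denotes reduction modulo $\fn$.

We are given a filtration $\bar\fa$ on $\bar R$ with $\bar\fa_{>0}=\bar I$, such that $B=\gr_{\bar\fa}\bar R$ is flat over $\bar A$ and $\bar\phi$ has order $\ge-m$. We assume that every fiber of $B$ over $\bar A$, with the bracket $\phi_B=\gr\bar\phi$, is the K-semistable degeneration of a klt singularity.

\begin{defn}\label{def:adm}
A pair $(J,\fa)$ of filtrations on $A$ and $R$ is \emph{admissible} if:
\begin{enumerate}[label=(\alph*),nosep]
\item $J_{>0}\subset\fn$, $I\subset\fa_{>0}$, $J_\lambda R\subset\fa_\lambda\subset J_\lambda+I$, and $\fa_\lambda\bar R=\bar\fa_\lambda$;
\item $G=\gr_\fa R$ is flat over $H=\gr_JA$, and $G\otimes_H\bar A\to B$ is bijective;
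\item $\phi$ has order $\ge-m$ for $\fa$.
\end{enumerate}
\end{defn}

Choose generators $\bar f_1,\dots,\bar f_N$ of $\bar\fa$, in degrees $w_i>0$. Grade $F=A[y_1,\dots,y_N]$ by $\deg y_i=w_i$, so that $\bar F$ surjects onto $B$. Each $B_\mu$ is a finite projective $\bar A$-module. By lifting an idempotent, choose a direct summand $P_\mu\subset F_\mu$ such that $\bar P_\mu\to B_\mu$ is bijective. Put $P=\bigoplus_\mu P_\mu$. An element of $P_\mu$ lies in $\fb P_\mu$, for an ideal $\fb\subset A$, exactly when its coefficients as a polynomial lie in $\fb$.

A \emph{lifting} is a tuple $f=(f_i)\in I^N$ that reduces to $(\bar f_i)$.

\begin{lem}\label{lem:expand}
For a lifting $f$, every $g\in R$ has a unique expansion $g=\sum_\mu g_\mu(f)$ with $g_\mu\in P_\mu$. Moreover $\bar g\in\bar\fa_\lambda$ if and only if $g_\mu\in\fn P_\mu$ for all $\mu<\lambda$.
\end{lem}

\begin{proof}
Modulo $\fn$, the evaluation map $\prod_\mu P_\mu\to R$ is a map of complete filtered modules that is bijective on graded pieces. So it is a filtered isomorphism modulo $\fn$. Both sides are $\fn$-adically complete, hence the map is surjective. Since $R$ is flat, the kernel equals $\fn$ times itself, and therefore vanishes.
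\end{proof}

We fix a finite set of \emph{equations} $e$, each with a degree $d_e$. They are of two kinds.
\begin{itemize}[nosep]
\item Choose homogeneous $q\in F$ whose reductions generate $\ker(\bar F\to B)$. For each $q$ put $e(f)=q(f)$ and $d_e=\deg q$.
\item For each sequence $i_1,\dots,i_{mn}$ put $d_e=\sum_k w_{i_k}-m$. Choose $p\in F_{d_e}$ with image $\phi_B(y_{i_1},\dots,y_{i_{mn}})$ in $B$, and put $e(f)=\phi(f_{i_1},\dots,f_{i_{mn}})-p(f)$.
\end{itemize}
The expression $e(\,\cdot\,)$ makes sense for an $N$-tuple in any $A$-algebra with a bracket. We have $e(y)=0$ in $B$, and $e(\bar f)\in\bar\fa_{>d_e}$. Define finite projective modules $U=\bigoplus_{\delta>0}U_\delta$ and $W=\bigoplus_{\delta>0}W_\delta$ by
\[
U_\delta=\bigoplus_{i:\,w_i>\delta}P_{w_i-\delta},\qquad W_\delta=\bigoplus_eP_{d_e-\delta}.
\]
We call $\delta$ the \emph{depth}. Only finitely many depths occur. The \emph{obstruction} $o(f)\in W$ of a lifting consists of the terms of degree $<d_e$ in the expansions of all the $e(f)$. By Lemma~\ref{lem:expand}, $o(f)\in\fn W$.

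For a filtration $J$ with $J_{>0}\subset\fn$, let $\fa(J,f)$ be the filtration on $R$ generated by $J$ and by the $f_i$ in degrees $w_i$. It satisfies Definition~\ref{def:adm}(a), since the $f_i$ generate $I$ by Lemma~\ref{lem:expand}.

\begin{lem}\label{lem:criterion}
\leavevmode
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item If $(J,\fa)$ is admissible, there is a lifting with $f_i\in\fa_{w_i}$ for all $i$. For every such lifting, $\fa=\fa(J,f)$.
\item For $\fa=\fa(J,f)$, the pair $(J,\fa)$ is admissible if and only if $o(f)_\delta\in J_\delta W_\delta$ for all $\delta$. In that case
\begin{equation}\label{eq:free}
\fa_\lambda=\{g:g_\mu\in J_{\lambda-\mu}P_\mu\text{ for all }\mu\},\qquad G=H\otimes_AP.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fa$ be a filtration containing $\fa(J,f)$ with $\fa_{>0}\subset\fn R+I$. Let $z_i\in G_{w_i}$ be the class of $f_i$. Consider the map $H\otimes_AP\to G$, $h\otimes p\mapsto hp(z)$. We claim that if it becomes surjective after $\otimes_H\bar A$, then \eqref{eq:free} holds and $\fa=\fa(J,f)$.

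The graded pieces of $G$ are finite $A$-modules, so the map is surjective by induction on the degree and Nakayama's lemma. Hence every $g\in\fa_\lambda$ is congruent modulo $\fa_{>\lambda}$ to some $p(f)$ with $p\in\sum_\mu J_{\lambda-\mu}P_\mu$. Repeat this with the remainder. The remainders tend to zero, and the sum of the polynomials converges coefficientwise because $J_{>0}\subset\fn$. So $\fa_\lambda$ is contained in the set in \eqref{eq:free}. That set is contained in $\fa(J,f)_\lambda\subset\fa_\lambda$, so all three are equal. Passing to graded pieces gives $G=H\otimes_AP$, and the claim follows.

(1). Lift $\bar f_i$ to $\fa_{w_i}$ and subtract its component in $A$, which lies in $J_{w_i}$. This gives the lifting. The claim applies to any such lifting by Definition~\ref{def:adm}(b).

(2). If the pair is admissible, then $e(f)\in\fa_{d_e}$, and \eqref{eq:free} gives the condition on $o(f)$.

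Conversely, assume the condition and expand $e(f)=\sum r_\mu(f)$. The coefficients of $r_\mu$ lie in $J_{d_e-\mu}$ for $\mu<d_e$, and in $\fn$ for $\mu=d_e$. The terms with $\mu>d_e$ lie in $\fa_{>d_e}$. So $e(f)\in\fa_{d_e}$, and its class in $G\otimes_H\bar A$ is zero. The algebra $G\otimes_H\bar A$ is generated by the $z_i$, so the equations of the first kind show that it is a quotient of $B$. The claim now gives \eqref{eq:free}, and hence (b). The equations of the second kind give $\phi(f_{i_1},\dots,f_{i_{mn}})\in\fa_{\sum w_{i_k}-m}$. By \eqref{eq:free} and the chain rule, this implies (c).
\end{proof}

\subsection{Normal liftings}
Identify $\bar P$ with $B$. Define a depth-preserving linear map $\ell\colon\bar U\to\bar W$ by
\[
e(y+\epsilon u)=\epsilon\,\ell(u)_e\quad\text{in }B[\epsilon]/(\epsilon^2).
\]
Over a residue field of $\bar A$, an element $u$ of depth $\delta$ with $\ell(u)=0$ defines a derivation $y_i\mapsto u_i$ of degree $-\delta$. This derivation preserves $B_+$ by the definition of $U$. It annihilates $\phi_B$ by the equations of the second kind. So $u=0$ by Lemma~\ref{lem:rigid}.

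Thus $\ell$ is injective on every fiber, and hence split injective. Since $W$ is projective, we can fix a depth-preserving $A$-linear map
\[
\rho\colon W\to U\qquad\text{with}\qquad\bar\rho\circ\ell=\mathrm{id}.
\]
A lifting $f$ is \emph{normal} if $\rho(o(f))=0$.

\begin{lem}\label{lem:newton}
A normal lifting exists.
\end{lem}

\begin{proof}
Let $f$ be a lifting, let $u\in\fn^kU_\delta$ with $k\ge1$, and put $f'=f+u(f)$. Expand $e(f)=r(f)$ with $r\in\prod P_\mu$. The series $\bar r$ has only terms of degree $>d_e$. We have
\[
e(f')-r(f')=\bigl(e(f')-e(f)\bigr)-\bigl(r(f')-r(f)\bigr).
\]
We compute the right side by Taylor's formula in $\fn^kR/\fn^{k+1}R=(\fn^k/\fn^{k+1})\otimes_{\bar A}\bar R$, filtered by $\bar\fa$. The first difference has order $\ge d_e-\delta$, and its class in that degree is $\ell(u)_e$. The second has order $>d_e-\delta$. Therefore
\[
o(f')\equiv o(f)+\ell(u)+(\text{terms of depth}<\delta\text{ in }\fn^kW)\pmod{\fn^{k+1}W}.
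\]

Suppose that $\rho(o(f))\in\fn^kU$; this holds for $k=1$. Let $\delta$ be the largest depth in which $\rho(o(f))$ is non-zero modulo $\fn^{k+1}$, and take $u=-\rho(o(f))_\delta$. Then $\rho(o(f'))$ lies in $\fn^kU$ and vanishes modulo $\fn^{k+1}$ in all depths $\ge\delta$. After finitely many such steps we reach a lifting, congruent to $f$ modulo $\fn^k$, for which $\rho\circ o$ vanishes modulo $\fn^{k+1}$. These liftings converge as $k\to\infty$. The limit is normal, because $o(f)$ modulo $\fn^k$ depends only on $f$ modulo $\fn^k$.
\end{proof}

\begin{thm}\label{thm:normal}
Let $f$ be a normal lifting. Let $J^f$ be the filtration generated by the coefficients of $o(f)_\delta$ in degree $\delta$, for all $\delta$. The admissible pairs are exactly the pairs $(J,\fa(J,f))$ with $J^f\subset J$ and $J_{>0}\subset\fn$.
\end{thm}

\begin{proof}
These pairs are admissible by Lemma~\ref{lem:criterion}(2). Conversely, let $(J,\fa)$ be admissible, and write $\fa=\fa(J,g)$ for a lifting $g$. Expand
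\[
f_i-g_i=\sum_{\mu>0}u_{i,\mu}(g),\qquad u_{i,\mu}\in\fn P_\mu.
\]
The terms with $\mu<w_i$ form an element $u\in\fn U$. Let $\tilde J$ be generated by $J$ and by the coefficients of $u_\delta$ in degree $\delta$. The pair $(\tilde J,\tilde\fa)$ with $\tilde\fa=\fa(\tilde J,g)$ is admissible, and $f_i\in\tilde\fa_{w_i}$. So $\tilde\fa=\fa(\tilde J,f)$ and $J^f\subset\tilde J$, by Lemma~\ref{lem:criterion}. It remains to prove that $\tilde J=J$.

Put $H=\gr_{\tilde J}A$ and $H'=H/(\fn H+H_+^2)$. Then $H'=\bar A\oplus Q$, where $Q$ is positively graded and $Q^2=0$. The ring $G'=\gr_{\tilde\fa}R\otimes_HH'$ carries a bracket. By flatness, $G'/QG'=B$ and $QG'=Q\otimes_{\bar A}B$. Taking classes of coefficients in $Q$ gives elements
\[
[u]\in Q\otimes\bar U,\qquad[o(f)],\ [o(g)]\in Q\otimes\bar W.
\]
Let $z,z'\in(G')^N$ be the classes of $g,f$. In the expansions of $f_i-g_i$, $e(g)$ and $e(f)$, the terms of degree exactly $w_i$ or $d_e$ have coefficients in $\fn$, and so vanish in $G'$. Hence
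\[
z'=z+[u],\qquad e(z)=[o(g)]_e,\qquad e(z')=[o(f)]_e.
\]
Since $Q^2=0$, Taylor's formula gives $[o(f)]=[o(g)]+\ell[u]$. Applying $\bar\rho$ and using that $f$ is normal, we obtain
\[
[u]=-\bar\rho\,[o(g)].
\]

Let $Q'\subset Q$ be the image of $\bigoplus_{\lambda>0}J_\lambda$. Since $(J,\fa(J,g))$ is admissible, $[o(g)]\in Q'\otimes\bar W$. So the classes of the coefficients of $u$ lie in $Q'$. These classes generate $Q$ together with $Q'$, and thus $Q'=Q$. By induction on the degree and Nakayama's lemma, $\gr_JA\to H$ is surjective. That is, $\tilde J_\lambda=J_\lambda+\tilde J_{>\lambda}$ for all $\lambda$. Iterating gives $\tilde J_\lambda\subset\bigcap_k(J_\lambda+\fn^k)=J_\lambda$.
\end{proof}

\section{Families with constant local volume}

\subsection{Reduced base schemes}

\begin{prop}\label{prop:reduced}
Consider a locally stable family of klt singularities with constant local volume over a reduced scheme $S$. Then
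\begin{equation}\label{eq:good}
\fa_\lambda=\{g\in\cO_X:v_s(g|_{X_s})\ge\lambda\text{ for all }s\}
\end{equation}
is a filtration with $\fa_{>0}=I$, and $\phi$ has order $\ge-m$ for it. Each $\cO_X/\fa_\lambda$ is finite and flat over $S$, with fibers $\cO_{X_s}/\fa_\lambda(v_s)$.
\end{prop}

\begin{proof}
We may assume that $S$ is affine. For a reduced $S$-scheme $T$, call a collection of ideals $\fa_\lambda\subset\cO_{X_T}$ \emph{good} if the quotients are finite and flat over $T$, with fibers $\cO_{X_t}/\fa_\lambda(v_t)$. A section of a vector bundle on $T$ is zero if it vanishes at every point. So a good collection is given by \eqref{eq:good} over $T$. In particular it is an ideal sequence, and $\phi$ has order $\ge-m$ for it by Lemma~\ref{lem:order}(1).

By Theorem~\ref{thm:known}(4), a good collection exists over the normalization $S'$ of $S$, and all the rings $\gr_{v_s}\cO_{X_s}$ are generated in degrees from one finite set $\Lambda_0\subset\bR_{>0}$. It follows that every good collection $\fa$ is a filtration. Indeed, let $\fb\subset\fa$ be the filtration generated by the $\fa_\lambda$ with $\lambda\in\Lambda_0$. Then $\fb_{>0}=I$. On each fiber we have $\fa_\lambda=\fb_\lambda+\fa_\mu$ for all $\mu\ge\lambda$, and $\fa_\mu\subset\fb_\lambda$ for large $\mu$ by Izumi's inequality \cite{Li18}. As $\cO_{X_T}/\fa_\lambda$ is flat, the finite $\cO_T$-module $\fa_\lambda/\fb_\lambda$ has zero fibers. So it vanishes.

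It remains to descend the good collection from $S'$ to $S$. For a finite set $\Lambda\subset\bR_{>0}$, the ideals $\fa_\lambda$ with $\lambda\in\Lambda$ define a morphism from $S'$ to a fiber product over $S$ of Hilbert schemes of points of $X/S$. Its scheme-theoretic image $S_\Lambda$ is reduced and finite over $S$, and $\cO_S\subset\cO_{S_\Lambda}\subset\cO_{S'}$. These subalgebras increase with $\Lambda$, so they stabilize. Let $T=S_\Lambda$ for large $\Lambda$. Then $T$ carries a good collection.

The ideals $\fa_\lambda(v_s)$ are defined over $\kappa=\kappa(s)$ and commute with field extension. So the fiber $T_s$ has a single point, with residue field $\kappa$. A tangent vector to $T_s$ gives a filtration on $X_s\times\Spec\kappa[\epsilon]/(\epsilon^2)$. Apply Section~\ref{sec:normal} to the completion of this constant family, with $\fn=(\epsilon)$ and $\bar\fa=\fa_\bullet(v_s)$. Together with the filtration $J$ for which $J_{>0}=0$, both our filtration and the constant one form admissible pairs. They coincide by Theorem~\ref{thm:normal}. Since $T$ is embedded in the product of Hilbert schemes, the tangent vector is zero. Hence $T_s=\Spec\kappa(s)$ for all $s$, and $T=S$ by Nakayama's lemma.
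\end{proof}

\subsection{Local stability}
The small modification in the next proof is a case of \cite[Thm.~5.41]{Kol23}. We include its construction.

\begin{prop}\label{prop:dvr}
Theorem~\ref{thm:auto}(1) holds when $S$ is the spectrum of a DVR.
\end{prop}

\begin{proof}
Let $s$ and $\eta$ be the closed and generic points. The scheme $X$ is normal. After shrinking around $x_s$, both $X$ and $X_s$ are irreducible. Choose a rational $\epsilon\in(0,1)$ smaller than the log discrepancy of every prime divisor on or over $(X_s,\Delta_s)$.

On a log resolution of $(X,\Delta+X_s)$, take as boundary the strict transform of $\Delta+X_s$ plus $1-\epsilon$ times the reduced exceptional divisor. This pair is plt. It becomes klt after subtracting a small multiple of the closed fiber, which is a principal divisor. By \cite[Thm.~1.2]{BCHM} it has a log canonical model $g\colon(Y,\Theta)\to X$. The pair $(Y,\Theta)$ is plt, $Y$ is Cohen--Macaulay, and the strict transform $Y'$ of $X_s$ is normal. Write
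\[
(K_Y+\Theta)|_{Y'}=K_{Y'}+\Theta'=(g|_{Y'})^*(K_{X_s}+\Delta_s)-\Gamma,
\]
where $\Theta'$ is the different.

At a codimension one point of $X_s$, the scheme $X$ is regular. Every exceptional divisor centered there has log discrepancy $>\epsilon$ for $(X,\Delta+X_s)$, by inversion of adjunction \cite[Cor.~1.4.5]{BCHM}. So $g$ is an isomorphism over these points, and $\Gamma$ is exceptional over $X_s$. Since $-\Gamma$ is relatively ample, the negativity lemma gives $\Gamma\ge0$. Every contracted curve in $Y'$ then lies in the support of $\Gamma$.

It follows that the coefficients of $\Theta'$ are less than $1-\epsilon$. If a $g$-exceptional divisor contained a prime divisor of $Y'$, the latter would have coefficient $\ge1-\epsilon$ in the different. So this does not happen. The fiber $Y_s$ is connected and Cohen--Macaulay, hence connected in codimension one. Therefore $Y_s=Y'$. Now $Y'$ is Cartier, so no $g$-exceptional divisor meets it at all. After shrinking $X$, the morphism $g$ is small and $(Y,g^{-1}_*\Delta)\to S$ is locally stable, with closed fiber $(Y_s,\Theta')$.

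Since $K_{X_\eta}+\Delta_\eta$ is $\bQ$-Cartier and $K_Y+g^{-1}_*\Delta$ is $g$-ample, $g$ is an isomorphism on generic fibers. By properness, $x$ lifts to a section $y$. Let $w$ be the minimizer of $y_s\in(Y_s,\Theta')$. The inclusion of local rings gives $\vol_{X_s}(w)\le\vol_{Y_s}(w)$. Using Theorem~\ref{thm:known}(2) on $Y$, we get
\[
\hvol(s)\le(1-w(\Gamma))^n\,\vol_{Y_s}(w)\le\hvol(y_s;Y_s,\Theta')\le\hvol(\eta).
\]
The two ends are equal, so $w(\Gamma)=0$. Hence $y_s$ lies on no contracted curve. By Zariski's main theorem, $g$ is an isomorphism over a neighborhood of $x_s$. So $K_X+\Delta$ is $\bQ$-Cartier there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auto}]
Fix $s\in S$. Choose $m$ such that $m\Delta$ is Cartier on $X^\circ$ and $m(K_{X_s}+\Delta_s)$ is Cartier. Put $\cM=\omega^{\otimes m}_{X^\circ/S}(m\Delta)$.

Let $(T,t)\to(S,s)$ be a morphism from the spectrum of a DVR. By Proposition~\ref{prop:dvr} and inversion of adjunction, $(X_T,\Delta_T)$ is klt near $x_t$. So $\cO_{X_T}(m(K_{X_T}+\Delta_T))$ is Cohen--Macaulay there \cite[Cor.~5.25]{KM98}. Its restriction to $X_t$ is then reflexive, hence invertible by the choice of $m$. By Nakayama's lemma the sheaf itself is invertible at $x_t$. Lemma~\ref{lem:valuative} now shows that $\cM$ is trivial near $x_s$. This proves (1).

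Proposition~\ref{prop:reduced} applies locally near the section, and the filtrations glue by \eqref{eq:good}. By Lemma~\ref{lem:order}(1), the bracket $\gr\phi$ defines the required boundary on $\Spec_S\gr_\fa\cO_X$. This proves (2).
\end{proof}

\section{Families with varying local volume}

\subsection{Deformations of negative weight}

\begin{lem}\label{lem:strict}
Keep the notation of Section~\ref{sec:normal}, and let $\bar A\to\kappa$ be a homomorphism to a field. Let $D$ be a $\kappa$-algebra with a bracket $\phi_D$ and an augmentation $D\to\kappa$. Let $z_1,\dots,z_N$ lie in the augmentation ideal, and let $o\in W\otimes\kappa$. Assume that
\[
P\otimes\kappa\to D,\quad p\mapsto p(z),
\]
is bijective and that $e(z)=o_e(z)$ for every equation $e$.
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $\Spec D$ is a normal variety of dimension $n$, and $\phi_D$ defines a klt pair on it.
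\item If $\rho(o)=0$ and $o\ne0$, its local volume at the marked point is strictly larger than that of the cone $\Spec(B\otimes\kappa)$ at the vertex.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Choose a homomorphism $\xi$ from the group generated by $m$ and the $w_i$ to $\bZ$, positive on all $w_i$ and on all depths of $W$. It exists by rational approximation of the inclusion into $\bR$. Put
\[
\tilde z_i=t^{\xi(w_i)}z_i,\qquad\mathcal D=\kappa[t,\tilde z_1,\dots,\tilde z_N]\subset D[t],\qquad\tilde\phi=t^{-\xi(m)}\phi_D.
\]
Computing the equations with the bracket $\tilde\phi$, we find
\begin{equation}\label{eq:homog}
e(\tilde z)=\sum_\delta t^{\xi(\delta)}o_{\delta,e}(\tilde z).
\end{equation}
So $\tilde\phi$ preserves $\mathcal D$, and $\mathcal D/t\mathcal D$ is a quotient of $B\otimes\kappa$. The ring $\mathcal D$ is positively graded by the degree in $t$. By the graded Nakayama lemma, evaluation at $\tilde z$ maps $(P\otimes\kappa)[t]$ onto $\mathcal D$. It is injective by assumption. Thus $\mathcal D/t\mathcal D=B\otimes\kappa$, and $\tilde\phi$ reduces to $\phi_B$.

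Near the central fiber, $\Spec\mathcal D$ is therefore normal of dimension $n+1$, and the pair defined by $\tilde\phi$ is klt by inversion of adjunction \cite[Thm.~5.50]{KM98}. Both properties hold everywhere, because the grading contracts $\Spec\mathcal D$ to the vertex. As $\mathcal D[t^{-1}]=D[t^{\pm1}]$, this proves (1).

(2). We have obtained a locally stable family over $\bA^1_\kappa$, with section $\tilde z=0$. Lower semi-continuity gives the weak inequality. Suppose that equality holds. Then this family has constant local volume.

Apply Section~\ref{sec:normal} to its completion, with base $\kappa[[t]]$ and ideal $(t)$. Use the base change along $\bar A\to\kappa\to\kappa[[t]]$ of $\bar P$, of the equations, and of $\bar\rho$. Proposition~\ref{prop:reduced} gives an admissible pair with $J_{>0}=0$. On the other hand, by \eqref{eq:homog} the lifting $\tilde z$ has obstruction $\sum_\delta t^{\xi(\delta)}o_\delta$. Since $\rho$ preserves depth, $\tilde z$ is normal. Theorem~\ref{thm:normal} then forces $o=0$, a contradiction.
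\end{proof}

\subsection{The universal degeneration}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $S$ be affine and $L$ trivial. Let $A$ be the completion of $\cO(S)$ along the radical ideal of $Z$, and let $\fn\subset A$ be the extended ideal. Let $R$ be the completion of $\cO(X)$ along $x(Z)$. Proposition~\ref{prop:reduced}, applied over the reduced scheme $Z$, provides a filtration $\bar\fa$. So we are in the setting of Section~\ref{sec:normal}.

\emph{Step 1: degenerations along $Z$ are the admissible pairs for which $J$ has cosupport $V(\fn)$.} Such an admissible pair descends to a degeneration by \S\ref{ss:filt}. Conversely, let $(J,\fa)$ be a degeneration. Then $\fa_\lambda\bar R\subset\bar\fa_\lambda$ by \eqref{eq:good}. Equality holds on the fibers and $\bar R/\bar\fa_\lambda$ is flat, so equality holds by Nakayama's lemma. In each degree, $G\otimes_H\bar A\to B$ is a map of finite projective modules that is bijective on fibers. So it is bijective, and the pair is admissible.

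\emph{Step 2: the cosupport.} Fix a normal lifting $f$. Put $J=J^f$ and $\fa=\fa(J,f)$, with graded rings $H$ and $G$. We show that $J$ has cosupport $V(\fn)$. We know that $J_{>0}\subset\fn$. Let $\fp$ be a prime of $A'=A/J_{>0}=H/H_+$.

The algebra $G'=G\otimes_HA'$ is flat and of finite type over $A'$. It is positively graded with $G'_0=A'$. The set of points of $\Spec G'$ at which the fiber is not normal is closed \cite[12.1.6]{EGA} and torus invariant. If non-empty, it would contain the vertex over a maximal ideal of $A'$. But every maximal ideal contains $\fn$, and the fibers of $B$ are normal. So all fibers of $G'$ are normal. Being positively graded, they are domains.

By \eqref{eq:free},
\[
R/(\fa_\lambda+J_{>0}R)=\bigoplus_{\mu<\lambda}P_\mu\otimes A'.
\]
These flat $A'$-algebras are killed by a power of $I$, so they are quotients of $\cO(X)\otimes_{\cO(S)}A'$. They define an ideal sequence on $X\times_S\Spec\kappa(\fp)$ that is cofinal with the powers of the ideal of the marked point. Its graded ring is the domain $G'\otimes\kappa(\fp)$, so it is the ideal sequence of a valuation $w$.

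This graded ring has the same Hilbert function as $\gr_{v_s}\cO_{X_s}$, where $s\in Z$ is given by a maximal ideal containing $\fp$. Hence it has dimension $n$, and $\vol(w)=\vol(v_s)=V$. The bracket has order $\ge-m$ for $w$, so the log discrepancy of $w$ is at most $1$ by Lemma~\ref{lem:order}(2). The local volume of this fiber is thus at most $V$. So $\fp$ maps into $Z$, that is, $\fp$ contains $\fn$.

Statement (1) now follows from Step 1, Theorem~\ref{thm:normal}, and the formula $G=H\otimes_AP$.

\emph{Step 3: base change and gluing.} Let $T\to S$ be a morphism of affine schemes. The locus of volume $V$ in $T$ is the preimage of $Z$, and the filtration of Proposition~\ref{prop:reduced} over its reduction is the pullback of $\bar\fa$. So we may pull back $\bar f$, $P$, the equations and $\rho$. Expansions pull back to expansions. Hence the pullback of $f$ is normal, and its obstruction is the pullback of $o(f)$. This proves (2). Applied to open immersions, together with the uniqueness in (1), it shows that the local constructions glue. So (1) and (2) hold for every $S$.

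\emph{Step 4: the fibers.} The morphism $X_0\to S_0$ is flat, affine and of finite type. It carries the homogeneous bracket $\gr\phi$, with values in the pullback of $x^*L$, and the section induced by $x$. Its fibers over $Z$ are the K-semistable degenerations, by Definition~\ref{def:degen}(b) and Lemma~\ref{lem:order}(1).

Let $\chi\colon H\to\kappa$ be any point of $S_0$ in a chart. It kills $\fn$ by Step 2. The algebra $D=G\otimes_H\kappa$ equals $P\otimes\kappa$. Let $z_i\in D$ be the class of $f_i$. Let $o_\delta\in W_\delta\otimes\kappa$ be the image under $\chi$ of the class of $o(f)_\delta$ in $H_\delta\otimes W_\delta$. Then $e(z)=o_e(z)$ for all $e$, and $\rho(o)=0$. The coefficients of $o(f)$ generate $H$ over $H_0$, so $o=0$ exactly when the point lies on the zero section. Lemma~\ref{lem:strict} now gives (3) and (4).
\end{proof}

\subsection{Weighted blow-ups}
Let $(J,\fa)$ be the universal degeneration. Its degrees may be irrational, so we first replace them by integers. Cover $S$ by finitely many charts as in the last proof, and fix the choices of Section~\ref{sec:normal} on each. Let $\Lambda$ be the finite set of all the $w_i$ and all the depths of $W$, and let $\Sigma$ be the monoid generated by $\Lambda$. Choose a homomorphism $\xi$ from the group generated by $\Lambda$ and $m$ to $\bZ$ such that
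\begin{equation}\label{eq:sign}
\operatorname{sign}\xi(\lambda-\mu)=\operatorname{sign}(\lambda-\mu)\qquad\text{for }\mu\in\Sigma\text{ and }\lambda\in\Lambda\cup\{0,m\}\cup\{d_e\}_e.
\end{equation}
A multiple of any $\bQ$-valued homomorphism close enough to the inclusion will do. Indeed, such a homomorphism is at least $\mu/2$ at each $\mu\in\Sigma$, so only finitely many $\mu$ need to be considered.

Let $J^\xi$ and $\fa^\xi$ be the filtrations generated by the ideals $J_\lambda$, respectively $\fa_\lambda$, placed in degree $\xi(\lambda)$, for $\lambda\in\Lambda$. They are defined on all of $S$ and $X$, and $J^\xi$ has cosupport $Z$.

\begin{lem}\label{lem:integer}
The bracket has order $\ge-\xi(m)$ for $\fa^\xi$. The morphism $\Spec_S\gr_{\fa^\xi}\cO_X\to\Spec_S\gr_{J^\xi}\cO_S$ is a locally stable family of klt singularities, with local volume $>V$ outside the zero section.
\end{lem}

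\begin{proof}
Work on a completed chart, with normal lifting $f$. For $\lambda\in\Lambda$, the ideals $J_\lambda$ and $\fa_\lambda$ are generated by monomials in the coefficients of $o(f)$ and the $f_i$. These monomials have degrees $\mu\in\Sigma$ with $\mu\ge\lambda$, and then $\xi(\mu)\ge\xi(\lambda)$ by \eqref{eq:sign}. So $J^\xi$ and $\fa^\xi$ have the same generators as $J$ and $\fa$, with $\xi$ applied to the degrees.

By \eqref{eq:sign}, the division of the terms of $e(f)$ into those with $\mu<d_e$, $\mu=d_e$ and $\mu>d_e$ is unchanged by $\xi$. The proof of Lemma~\ref{lem:criterion}(2) therefore applies with the new degrees. It gives the order of $\phi$ and the equality $\gr_{\fa^\xi}R=\gr_{J^\xi}A\otimes_AP$. Step 4 above then applies without change, taking the class of $o(f)_\delta$ in degree $\xi(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
By lower semi-continuity, $\hvol$ attains its minimum $V$. Suppose that it is not constant, so $Z\ne S$. Form
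\[
\mathcal X=\Spec_X\bigoplus_{k\in\bZ}\fa^\xi_k\tau^{-k}\longrightarrow\mathcal S=\Spec_S\bigoplus_{k\in\bZ}J^\xi_k\tau^{-k},
\]
with the bracket $\tau^{\xi(m)}\phi$ and the section induced by $x$. Over $\tau\ne0$ this is the original family times $\Gm$. Over $\tau=0$ it is the family of Lemma~\ref{lem:integer}. Since $\tau$ is a non-zero-divisor on both schemes, the morphism is flat by the local criterion. So it is a $\Gm$-equivariant locally stable family of klt singularities.

Let $\mathcal S^+\subset\mathcal S$ be the complement of the zero locus of $\bigoplus_{k>0}J_k^\xi\tau^{-k}$. It is the union of $(S\smallsetminus Z)\times\Gm$ and of the complement of the zero section in the divisor $\tau=0$. So the local volume is $>V$ on $\mathcal S^+$. The scheme $\mathcal S^+$ is integral. The quotient $S^{(1)}=[\mathcal S^+/\Gm]$ is the stack-theoretic Proj of $\bigoplus_{k\ge0}J^\xi_k$, that is, the weighted blow-up along $J^\xi$; see \cite{ATW24,Wlo22}. It is a Deligne--Mumford stack, proper over $S$, and it is isomorphic to $S$ over $S\smallsetminus Z$. Let $X^{(1)}$ be the quotient of $\mathcal X|_{\mathcal S^+}$. The morphism in (2) comes from $\mathcal X\to X\times_S\mathcal S$.

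Suppose that a torus $\mathbb T$ acts on the original family. Apply Theorem~\ref{thm:main}(2) to the action and the projection $\mathbb T\times S\to S$. It shows that $(J,\fa)$ is invariant, and hence so is $(J^\xi,\fa^\xi)$. Thus $\mathbb T\times\Gm$ acts on the new family. We may therefore repeat the construction on $\mathcal S^+$, and define $S^{(i)}$ and $X^{(i)}$ as quotients by $\Gm^i$.

The least local volumes form a strictly increasing sequence in a finite set that depends only on $n$, $m$ and $V$, by Theorem~\ref{thm:known}(3). So the process stops after a bounded number of steps, at a family of constant local volume. The filtration of Proposition~\ref{prop:reduced} on that family is torus invariant, and it gives (3).
\end{proof}

\subsection{Example: Deformations of a cusp}\label{ss:example}
We verify Example~\ref{ex:cusp}. Here $m=2$ and $\phi=h\cdot(\partial_x\wedge\partial_y)^{\otimes2}$. Setting $y'=y+bx$ gives
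\[
h=y'^2-x^3+(a-b^2)x^2+cy'+(d-bc)x.
\]
By \cite[\S5.3]{Che24}, the cusp with coefficient $\frac12$ has local volume $2/3$, and its minimizer is monomial with weights $(1,3/2)$. At a node or a smooth point the pair is formally toric, with local volume $1$ or $2$. So $Z$ is defined by $a-b^2$, $c$ and $d-bc$.

The ring $B$ is a polynomial ring. The module $U$ has rank one and depth $1/2$; it corresponds to adding a multiple of $x$ to the second coordinate. Up to signs and repetitions, the obstruction of the lifting $(x,y')$ consists of the last three terms of $h$, which have depths $1$, $3/2$ and $2$. It vanishes in depth $1/2$, so this lifting is normal. The description of $(J,\fa)$ follows.

On the line $b=t$, $a=t^2+t^k$, $c=d=0$, with $k\ge1$, the filtration $J$ is generated by $t^k$ in degree $1$. Over the ground field $\Bbbk$ we get $S_0=\Spec\Bbbk[t,\alpha]/(t^k)$, and the degenerate boundary is $\frac12(y'^2-x^3+\alpha x^2=0)$. Its local volume is $1>2/3$ for $\alpha\ne0$. Thus $S_0$ can be non-reduced even when $S$ is a smooth curve.

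\appendix

\section{A valuative criterion for Cartier divisors}

The following is a pointwise form of the valuative criteria in \cite[Ch.~4]{Kol23}.

\begin{lem}\label{lem:valuative}
Let $S$ be reduced, and let $X\to S$ be flat and of finite type, with normal fibers and a section $x$. Let $\cM$ be a line bundle on an open set $X^\circ$ whose complement has codimension $\ge2$ in every fiber. Fix $s\in S$. Suppose that $\cM_s$ is trivial near $x_s$, and that $\cM_T$ is trivial near $x_t$ for every morphism $(T,t)\to(S,s)$ from the spectrum of a DVR essentially of finite type over $S$. Then $\cM$ is trivial near $x_s$.
\end{lem}

\begin{proof}
Let $(A,\fm)=\cO_{S,s}$ and $R=\cO_{X,x_s}$, and replace $X^\circ$ by its preimage in $\Spec R$. We may assume that $\dim A>0$. For an $A$-module $N$ of finite length,
\[
H^0(X^\circ,\cO\otimes_AN)=R\otimes_AN,
\]
by normality of $X_s$, flatness, and induction on the length. This functor of $N$ is exact. Hence $N\mapsto H^1(X^\circ,\cO\otimes_AN)$ preserves injections.

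Let $(A',\fm')$ be a local $A$-algebra of finite length over $A$. The ring $R\otimes_AA'$ is local, because $x_s$ is a rational point of $X_s$. Units lift from the closed fiber, on which $\cM$ is trivial. So the class of $\cM_{A'}$ comes from a unique element of $H^1(X^\circ_{A'},1+\fm'\cO)$. Its logarithm is a class
\[
c(A')\in H^1(X^\circ,\cO\otimes_A\fm')\subset H^1(X^\circ,\cO\otimes_AA').
\]
This class is functorial in $A'$, and it vanishes exactly when $\cM_{A'}$ is trivial.

Let $\overline{\fm^k}$ be the integral closure of $\fm^k$, and let $a\in A\smallsetminus\overline{\fm^k}$. Then $\mathrm{ord}_E\,a<k\,\mathrm{ord}_E\,\fm$ for some exceptional divisor $E$ on the normalized blow-up of $\fm$. A curve transverse to $E$ at a general closed point gives a DVR $A_1$, with residue field finite over $\kappa(s)$, such that $a\notin\fm^kA_1$. Since $A/\overline{\fm^k}$ is Artinian, finitely many such DVRs give an injection
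\[
A/\overline{\fm^k}\hookrightarrow\prod_iA_i/\fm^kA_i.
\]
By hypothesis $c(A_i/\fm^kA_i)=0$, so $c(A/\overline{\fm^k})=0$. As $A$ is reduced and excellent, the ideals $\overline{\fm^k}$ are cofinal with the powers of $\fm$, by Rees's theorem \cite[Thm.~9.1.2]{HS06}. So $\cM$ is trivial modulo every $\fm^k$. Since units lift, we can choose compatible trivializing sections $\sigma_k$.

Let $F$ be a finite $R$-module extending $\cM^{-1}$. Then $H^0(X^\circ,\cM/\fm^k\cM)=\Hom_R(F,R/\fm^kR)$. The $\sigma_k$ therefore define an element of
\[
\Hom_R(F,\hat R)=\Hom_R(F,R)\otimes_R\hat R,
\]
where $\hat R$ is the $\fm R$-adic completion. Hence $\sigma_1$ lifts to a section $\sigma$ of $\cM$. In the same way, $\sigma_1^{-1}$ lifts to a section $\sigma'$ of $\cM^{-1}$. The product $\sigma\sigma'\in H^0(X^\circ,\cO)=R$ is congruent to $1$ modulo $\fm$, so it is a unit. Thus $\sigma$ trivializes $\cM$.
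\end{proof}

\end{document}
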